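# Minimal submanifolds as blow-up loci of Yang–Mills connections

Claude

*Autonomous unpublished manuscript*

**Contents**

0.1. Introduction

**1. Preliminaries**
1.1. Fermi coordinates and weights
1.2. The basic instanton
1.3. The Yang–Mills equation in radial gauge

**2. Formal solutions**
2.1. The model operator
2.2. Solutions to finite order

**3. Convergence away from the core**
3.1. A Cauchy–Kovalevskaya theorem
3.2. Approximate solutions and Jacobi fields

**4. Exact solutions**
4.1. A uniform estimate
4.2. The realization theorem

**5. Holomorphic cycles**
5.1. A global converse on projective manifolds
5.2. Final remarks

## 0.1. Introduction

Minimal submanifolds appear as concentration sets in many variational problems, and in each case one wants to know whether all of them appear. For nondegenerate submanifolds, this was answered for the Allen–Cahn equation by Pacard and Ritoré [PR], and in codimension two by De Philippis and Pigati [DP]. This paper treats codimension four, where the relevant equation is the Yang–Mills equation.

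Let $(M,g)$ have dimension $n\ge5$, and let $A_i$ be smooth Yang–Mills connections of bounded energy. Tian [Ti] proved that a subsequence converges away from a closed set to a connection $B$, and that
$$|F_{A_i}|^2dV\rightharpoonup |F_B|^2dV+\Theta\,H^{n-4}\lfloor S$$
with $S$ rectifiable. The pair $(S,\Theta)$ is the *blow-up locus*. It is a stationary varifold when $B$ is smooth, and a holomorphic cycle when the $A_i$ are Hermitian-Yang-Mills. Tian asked for the converse: which minimal submanifolds, and which calibrated cycles, are blow-up loci [Ti, Remark 13]?

Earlier gluing results for this problem are conditional. Brendle [Br] reduced the Yang–Mills gluing problem to a system of balancing equations along the submanifold. Walpuski [W1], [W2] glued $G_2$- and ${\rm Spin}(7)$-instantons along unobstructed calibrated submanifolds, assuming a suitable background instanton and a Fueter section of the kind considered in [DS], [Ha]. Related obstructions occur already in dimension four [Yi], [WY], [Ga]. This leaves open whether a blow-up locus must satisfy some condition beyond minimality.

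We will show that near the submanifold there is no further condition. *In a real-analytic Riemannian manifold, every compact piece of a minimal submanifold of codimension four with orientable normal bundle is the multiplicity-one blow-up locus of smooth ${\rm SO}(3)$ Yang–Mills connections on a fixed tubular neighborhood, with smooth limit* (Theorem 4.2.1). The submanifold may be closed, unstable or degenerate. Every positive integer multiplicity also occurs (Corollary 4.2.2).

For holomorphic cycles we obtain a global converse, which allows singularities. *On a polarized projective manifold, every effective cycle of complex codimension two is the blow-up locus of a sequence of Hermitian-Yang-Mills connections on a fixed bundle* (Theorem 5.1.1). This is a short deduction from theorems of Rekuski [Re] and Greb, Sibley, Toma and Wentworth [GSTW].

The main point in proving Theorem 4.2.1 is that the limit connection is not prescribed. We place an instanton of constant size $\lambda$ in each normal space and expand in powers of $\lambda$. The obstruction at order one is the mean curvature. The obstructions at orders two and three disappear if the corrections are allowed to grow polynomially, which amounts to choosing the curvature of the limit along the submanifold. There are no obstructions at higher orders.

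The price is an ill-posed problem, with data on a set of codimension four. We solve it by a Cauchy–Kovalevskaya argument that is uniform in $\lambda$. The factorial weights in that argument are modeled on those used for the Goursat problem [Hö, §5.1], and linear mixed Cauchy problems of a related kind were studied in [ES]. The same argument produces enough Jacobi fields to remove the approximate cokernel, so no nondegeneracy is needed.

These results do not settle Tian's conjectures on the dimension of the singular set. The connections of Theorem 4.2.1 are also not defined on all of $M$.

In Chapter 1 we put the equation in radial gauge. Chapter 2 solves it to any finite order, and Chapter 3 proves convergence outside the instanton core. Chapter 4 corrects the result to an exact solution. Chapter 5 treats holomorphic cycles.

## 1. Preliminaries

### 1.1. Fermi coordinates and weights

In Chapters 1–4, $(M,g)$ is real analytic of dimension $n=m+4\ge5$. We fix an embedded minimal $m$-submanifold $\Sigma$ with oriented normal bundle, and a compact domain $\Sigma_0\subset\Sigma$ with smooth, possibly empty, boundary. By elliptic regularity $\Sigma$ is real analytic. We shrink it to a relatively compact neighborhood of $\Sigma_0$.

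Let $Q\to\Sigma$ be the bundle of adapted orthonormal frames, with group $\Gamma={\rm O}(m)\times{\rm SO}(4)$. Let $X_1,\dots,X_m$ be the standard horizontal vector fields of the tangential and normal connections. Through the normal exponential map, tensors near $\Sigma$ become $\Gamma$-equivariant functions of $(x,y)\in Q\times\mathbb R^4$. Put $r=|y|$ and $\theta=y/r$.

In the frame $X_a,\ \partial_\beta=\partial/\partial y_\beta$,
$$g^{ab}=\delta^{ab}+O(r),\quad g^{a\beta}=O(r^2),\quad g^{\beta\gamma}=\delta^{\beta\gamma}+O(r^2),\quad dV=(1+O(r^2))\,dx\,dy.\tag{1.1.1}$$
The last formula expresses minimality. This frame differs from the orthonormal frame parallel along normal geodesics by a matrix ${\rm diag}(1+O(r),1)+O(r^2)$.

Below, $\Omega$ and $\Omega'$ denote rotation fields $y_\beta\partial_\gamma-y_\gamma\partial_\beta$.

**Lemma 1.1.1.** *For $p\ge1$, the Taylor term of degree $p$ of $g^{a\beta}\partial_\beta$ is a sum of terms $P(y)\Omega$ with $\deg P=p-1$. That of $g^{\beta\gamma}\partial_\beta\otimes\partial_\gamma$ is a sum of terms $P(y)\Omega\otimes\Omega'$ with $\deg P=p-2$. The coefficients are bounded by $C^{p+1}$.*

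*Proof.* By the Gauss lemma, these Taylor terms $V$ and $T$ satisfy $y_\beta V_\beta=0$ and $y_\gamma T_{\beta\gamma}=0$. Differentiating these identities gives
$$(p+1)V_\beta=y_\gamma(\partial_\gamma V_\beta-\partial_\beta V_\gamma),$$
$$p(p+1)T_{\beta\gamma}=y_\kappa y_\mu(\partial_\kappa\partial_\mu T_{\beta\gamma}+\partial_\beta\partial_\gamma T_{\kappa\mu}-\partial_\kappa\partial_\gamma T_{\beta\mu}-\partial_\beta\partial_\mu T_{\kappa\gamma}).$$
The first bracket is skew in $(\gamma,\beta)$. The second is skew in $(\kappa,\beta)$ and in $(\mu,\gamma)$. The bounds follow from analyticity. $\square$

Embed $Q$ analytically in a Euclidean space [Gr]. Fix a $\Gamma$-invariant complex neighborhood $Q_{\mathbb C}$ of $Q$ such that this embedding, the $X_a$ and the above Taylor coefficients extend holomorphically past its closure. Put $\delta(x)=\min\{1,{\rm dist}(x,\partial Q_{\mathbb C})\}$. Cauchy's estimate gives Nagumo's inequality for holomorphic $f$:
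$$\sup\delta^{j+1}|X_af|\le C(j+1)\sup\delta^j|f|.\tag{1.1.2}$$

A vector in a representation of ${\rm SO}(4)$ has *weight $\le w$* if its orbit spans a finite-dimensional space on which the generator of rotations of the $(y_1,y_2)$-plane has eigenvalues of modulus at most $w$. We apply this to forms in $y$ or $\theta$, with $x\in Q$ held fixed.

Polynomials of degree $p$ have weight $\le p$, and $\Omega$ has weight $\le1$. Upper bounds for weights add under equivariant multilinear maps. They are preserved by equivariant linear operators, by the infinitesimal action of $\Omega$, and by $X_a$. An operator has weight $\le p$ if it raises the sum of the weights of its arguments by at most $p$.

### 1.2. The basic instanton

Identify $\mathbb R^4$ with the quaternions, on which ${\rm SO}(4)$ acts by $y\mapsto q_1y\bar q_2$. Let $\mathfrak g={\rm Im}\,\mathbb H$. The basic instanton is
$$I=\frac{{\rm Im}(\bar y\,dy)}{1+r^2}.$$
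It is anti-self-dual for a suitable orientation, and we normalize its energy to be $8\pi^2$. It is invariant when ${\rm SO}(4)$ acts on $\mathfrak g$ by ${\rm Ad}\,q_2$. We call this gauge the *inner frame*.

The gauge transformation $\theta$ changes $I$ into ${\rm Im}(y\,d\bar y)/r^2(1+r^2)$. This form is invariant when ${\rm SO}(4)$ acts by ${\rm Ad}\,q_1$, and we call this gauge the *outer frame*. In both frames $\mathfrak g$ has weight $\le1$.

The two actions define ${\rm SO}(3)$-bundles $E$ (inner) and $E'$ (outer) near $\Sigma$. They are identified by $\theta$ off $\Sigma$. A connection on either is an equivariant pair $\alpha=(a,\phi)$, with covariant derivatives $\partial_\beta+a_\beta$ and $X_a+\phi_a$. We call $a$ the *vertical* part and $\phi$ the *horizontal* part.

Let $I_\lambda$ be the connection on $E$ whose vertical part is the pull-back of $I$ by $y\mapsto y/\lambda$ and whose horizontal part is zero. Put $\varrho=(\lambda^2+r^2)^{1/2}$.

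We write $Y(A)=d_A^*F_A$, and $J_A$ for the linearization of $Y$ at $A$. Then
$$d_A^*Y(A)=0,\qquad J_Ad_A\xi=[Y(A),\xi].\tag{1.2.1}$$

### 1.3. The Yang–Mills equation in radial gauge

The *tangential part* of a $1$-form $\alpha=(a,\phi)$ is $\alpha^\tau=(a|_{\{|y|=r\}},\,r\phi)$. We regard it as a function of $x$ and $t=\log(r/\lambda)$, with values in pairs of forms on the unit sphere $S^3$. A form is in *radial gauge* if $\alpha(\partial_r)=0$, and it is then determined by $u=\alpha^\tau$.

Define $\Lambda\ge0$ by $\Lambda^2=d^*d$ on vertical parts and $\Lambda^2=1+d^*d$ on horizontal parts, with operators taken on $S^3$. Its eigenvalues are integers [Fo]:

- Exact forms have eigenvalue $0$.
- Coexact forms have eigenvalues $k\ge2$, with weight $k-1$.
- Spherical harmonics of degree $l$ have eigenvalue $l+1$.

Thus on $\mathfrak g$-valued forms of weight $\le w$,
$$0\le\Lambda\le w+2.\tag{1.3.1}$$
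Let $\nabla$ denote the Levi-Civita connection of $S^3$, and $|\cdot|$ the $H^2(S^3)$-norm. This norm is submultiplicative up to a constant, and $|\nabla u|\le C(w+1)|u|$ on weight $\le w$.

**Lemma 1.3.1.** *In radial gauge, the equation $Y(\alpha)^\tau=0$ has the form*
$$(\partial_t^2-\Lambda^2)u=\sum_{p\ge0}r^pN_p(u)+\sum_{p\ge1}r^pM_pu,\tag{1.3.2}$$
*with the following properties.*

1. *$N_p$ is a polynomial of degree at most three and has weight $\le p$. Each of its monomials contains at most one derivative $\partial_t$, $\nabla$ or $X_a$.*
2. *$N_0$ is equivariant, has only quadratic and cubic terms, and involves no derivative other than $\nabla$.*
3. *$M_p$ is linear, of order at most two in $\nabla$ and $X_a$, and has weight $\le p-1$.*
4. *Each term of $N_p$ or $M_p$ contains at most $p$ derivatives $X_a$. Its coefficients are holomorphic on $Q_{\mathbb C}$, with norm at most $C^{p+1}$.*

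*Proof.* Write $g=dr^2+h$. The tangential equation is
$$\partial_r^2\alpha+\big(\tfrac12{\rm tr}_h\partial_rh-(\partial_rh)h^{-1}\big)\partial_r\alpha+h^{JK}\nabla^{h,\alpha}_JF_{K\,\cdot}=0.$$
Multiply it by $r^2$, and use the vectors $rX_a$ together with vectors tangent to $S^3$. In this frame $r^2h^{-1}$ is the product metric plus $\sum_{p\ge1}r^pk_p$. By Lemma 1.1.1, $k_p$ has weight $\le p$. The same then holds for the expansions of the inverse and the determinant. The commutators $[rX_a,rX_b]$ contribute $r^2$ times the curvature of $Q$, which has weight $\le1$.

Consequently all terms with at most one derivative of $u$ have the form stated in (1). The terms with $p=0$ are those of the flat four-dimensional equation, coupled to $m$ adjoint scalars. They give the left side and $N_0$.

The remaining terms are linear and of second order. If one of the derivatives is $rX_a$, its factor $r$ raises $p$ without raising the weight, so the term has weight $\le p-1$.

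Otherwise $J$ is a vertical index. By Lemma 1.1.1, the term is then a sum of expressions
$$P(\theta)\,\iota_{\Omega'}\nabla_\Omega du\quad(\deg P=p-2),\qquad P(\theta)\,\iota_{rX_a}\nabla_\Omega du\quad(\deg P=p-1).$$
Replace $\nabla_\Omega$ by the infinitesimal action of $\Omega$. The difference is algebraic and has weight $\le1$, so it contributes to $N_p$. The new second-order term has weight $\le p-1$. $\square$

The radial equation is propagated by (1.2.1). Let $\mu=r^3(1+O(r^2))$ be the volume density of $h$. In any region where $Y(\alpha)^\tau=0$,
$$\partial_r\big(\mu\,Y(\alpha)(\partial_r)\big)=0.\tag{1.3.3}$$
Where $Y(\alpha)^\tau=0$, the same identity holds for $J_\alpha w$ if $w$ is in radial gauge and $(J_\alpha w)^\tau=0$.

A polynomial $1$-form has *order $j$* if its coefficients are homogeneous of degree $j-1$ in $y$.

**Lemma 1.3.2.** (a) *Let $f$ be a polynomial form of order $j-2$, and write $r^2f^\tau=r^jf_0$. Then $f_0$ involves only eigenvalues $\Lambda\le j-2$. Moreover, $r^j(j^2-\Lambda^2)^{-1}f_0$ is the tangential part of a polynomial form of order $j$ in radial gauge.*

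(b) *If $\Lambda p=kp$ with $k>0$, then $r^kp$ is the tangential part of a polynomial form in radial gauge.*

*Proof.* Part (b) is the usual description of these eigenspaces [Fo].

In (a), $f_0$ is a sum of eigenvectors with $0<k\le j-2$ and $k\equiv j\pmod 2$, and of exact forms $dY_l$ with $l\le j-2$ and $l\equiv j\pmod 2$. For the first kind, multiply the form in (b) by $r^{j-k}$. For the second kind, let $P=r^lY_l$ and observe that $r^jdY_l=r^{j-l-2}(r^2dP-lP\,r\,dr)$. $\square$

## 2. Formal solutions

In this chapter we solve the Yang–Mills equation to any finite order in $\lambda$.

### 2.1. The model operator

Let $u_0(t)=I^\tau$ and $\mathcal L(t)=\Lambda^2+DN_0(u_0(t))$. The tangential Jacobi equation of $I$ is
$$\partial_t^2u=\mathcal L(t)u.\tag{2.1.1}$$
The operator $\mathcal L$ is symmetric and equivariant, and it preserves vertical and horizontal parts. The difference $\mathcal L-\Lambda^2$ is a first-order operator. Its coefficients are $O(e^{-2|t|})$, in the inner frame as $t\to-\infty$ and in the outer frame as $t\to+\infty$.

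On forms of bounded weight, (2.1.1) is a finite system of ordinary differential equations. At either end it has a basis of solutions asymptotic to $e^{\pm kt}p$, where $\Lambda p=kp$ and $k>0$, and to $p$ and $tp$, where $\Lambda p=0$. Let $\mathcal S^w$ be the space of its solutions of weight $\le w$. The Wronskian $\omega$ is a symplectic form on $\mathcal S^w$.

**Lemma 2.1.1.** *Let $f$ be a $1$-form of weight $\le w$, real analytic near $0\in\mathbb R^4$. Then $(J_I\alpha)^\tau=f^\tau$ has an analytic solution in radial gauge near $0$, of weight $\le w$, depending linearly and equivariantly on $f$. Every element of $\mathcal S^w$ that tends to zero as $t\to-\infty$ is analytic at $0$.*

*Proof.* In the inner frame, Lemma 1.3.2(a) constructs a formal power series solution term by term. It converges because $r=0$ is a regular singular point of a finite linear system [CL, Ch. 4].

Taking $f=0$ and starting from the forms in Lemma 1.3.2(b), we obtain a basis of the solutions that decay at $-\infty$. $\square$

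Call a form *even* if it is fixed by $-1\in{\rm SO}(4)$.

**Lemma 2.1.2.** *Let $j\ge3$. Every element of $\mathcal S^j$ is the sum of one that tends to zero as $t\to-\infty$ and one that is $O(e^{jt})$ as $t\to+\infty$. For $j=2$, the same holds for elements whose vertical part is even.*

*Proof.* Take $\omega$-orthogonal complements, separately for horizontal, even vertical and odd vertical forms. We must show that a solution $u$ vanishes if
$$u=O(|t|)\ \text{ at }-\infty,\qquad u=O(e^{-(j+1)t})\ \text{ at }+\infty.$$

A horizontal solution of this kind decays at both ends. It vanishes because $\mathcal L=1+d_{u_0}^*d_{u_0}$ on horizontal parts.

Now let $u$ be vertical. As $t\to-\infty$ we have $u=d\xi_0+t\,d\xi_1+O(e^t)$. The conserved quantity in (1.3.3) is zero at $+\infty$ and equals $\pm d^*d\xi_1$ at $-\infty$. Hence $d\xi_1=0$.

Since $I$ is anti-self-dual, (2.1.1) factors as $(\partial_t-D)(\partial_t+D)u=0$, where $D=\pm *d_{u_0}$ is symmetric. Put $\sigma=(\partial_t+D)u$. Then
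$$\frac d{dt}\langle\sigma,u\rangle_{L^2}=\|\sigma\|_{L^2}^2.$$
The pairing on the left tends to zero at both ends, so $\sigma=0$.

After subtracting $d_I$ of a cut-off of $\xi_0$, the form $u$ is therefore a $W^{1,2}$ infinitesimal anti-self-dual deformation of $I$ on $S^4$. Modulo gauge, these deformations are generated by translations and the dilation [AHS]. Thus
$$u=\iota_VF_I+d_I\zeta\quad\text{on }\mathbb R^4\setminus\{0\},$$
where $V$ is a combination of those vector fields. The variation of the energy density is
$$2\langle F_I,d_Iu\rangle\,dy=L_V\big(|F_I|^2dy\big),\qquad |F_I|^2=48(1+r^2)^{-4}.$$
The left side is $O(r^{-7-j})$. On the right, the dilation contributes a term of exact order $r^{-8}$, and a translation contributes an odd term of exact order $r^{-9}$. Hence $V=0$ in both cases of the lemma.

Since $u$ is in radial gauge, $\zeta$ is independent of $t$. Letting $t\to+\infty$ shows that $\zeta$ is constant in the outer frame. Then $u=[u_0,\zeta]$, which has exact order $e^{-2t}$ unless $\zeta=0$. So $u=0$. $\square$

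We also need the nonnegative quadratic form
$$q(v)=\int_{\mathbb R^4}|\nabla_Iv|^2+2\langle F_I\cdot v,v\rangle\qquad\text{on }\dot H^1\big(\mathbb R^4;(\mathbb R^4\oplus\mathbb R^m)\otimes\mathfrak g\big).$$
Here $F_I\cdot v$ is the usual curvature term in $J_I$, and it involves only the vertical part. On vertical parts, $q$ is a positive combination of $\|d_I^+v\|^2$ and $\|d_I^*v\|^2$.

The curvature term is compact, so the null space $\mathcal Z$ of $q$ is finite-dimensional. Its elements are vertical and satisfy $d_I^+Z=0=d_I^*Z$. In the outer frame they have expansions $cr^{-2}+O(r^{-3})$, and $d_I^*Z=0$ forces $c=0$. Thus
$$Z=O(r^{-3}),\qquad\nabla_IZ=O(r^{-4}).$$
Fix $w_0$ such that all of $\mathcal Z$ has weight $\le w_0$.

Compactness and Hardy's inequality give
$$q(v)\ge c\int|\nabla_Iv|^2+(1+r^2)^{-1}|v|^2\tag{2.1.2}$$
whenever $v$ is $L^2$-orthogonal to $\mathcal Z$ on the unit ball.

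### 2.2. Solutions to finite order

We work in the outer frame on $t\ge t_0\ge0$. Let $\mathcal X$ be the space of continuous functions $v(t)$, with values in forms on $S^3$, having a limit $v^\infty$ and finite norm
$$\|v\|=|v^\infty|+\sup_{t\ge t_0}e^{t/2}|v(t)-v^\infty|.$$
Products are bounded in this norm. Let $\Pi_j$ be the projection onto $\ker(\Lambda-j)$.

**Lemma 2.2.1.** *If $t_0$ is large, then for every $j\ge1$ there is an equivariant linear operator $G_j$, on elements of $\mathcal X$ of weight $\le j$, such that $v=G_jf$ satisfies*
$$(\partial_t+j)^2v-\mathcal Lv=f-\Pi_jf^\infty,\qquad v^\infty=(j^2-\Lambda^2)^{-1}(1-\Pi_j)f^\infty.$$
*If $f$ has weight $\le j-s$, then*
$$\|v\|+(j+1)^{-1}\|\partial_tv\|\le\frac{C}{j(1+s)}\|f\|.\tag{2.2.1}$$
*The constants $t_0$ and $C$ are independent of $j$ and $s$.*

*Proof.* First replace $\mathcal L$ by $\Lambda^2$. By (1.3.1), the eigenvalues that occur satisfy $k\le j-s+2$. This gives the estimate for $v^\infty$.

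For $f-f^\infty$, factor the operator as $(\partial_t+j-\Lambda)(\partial_t+j+\Lambda)$. Invert the second factor by integrating from $t_0$. In the weight $e^{t/2}$, this inverse has norm at most $(j-\frac12)^{-1}$.

Invert the first factor by integrating from $t_0$ on the eigenspaces $k<j$, and from $+\infty$ on the eigenspaces $k\ge j$. On each eigenspace the norm is at most $|j-k-\frac12|^{-1}\le C/(1+s)$. The eigenspaces are orthogonal, so (2.2.1) follows. The bound for $\partial_tv$ is read off from the first-order equation.

Finally, $(\mathcal L-\Lambda^2)v$ has limit zero and norm at most $Cje^{-t_0}\|v\|$. For large $t_0$, a Neumann series restores $\mathcal L$ uniformly in $j$. $\square$

We look for a solution of (1.3.2) of the form
$$u=\sum_{j\ge0}r^jv_j(x,t),\qquad v_0=u_0.$$
Since $r=\lambda e^t$, this is a power series in $\lambda$. Its coefficients must satisfy
$$(\partial_t+j)^2v_j-\mathcal Lv_j=f_j,\tag{2.2.2}$$
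where $f_j$ is the coefficient of $r^j$ in the right side of (1.3.2), evaluated on $\sum_{i<j}r^iv_i$.

We say that $v_j$ has *type $j$* if the following hold:

- $v_j$ and $\partial_tv_j$ are equivariant holomorphic maps $Q_{\mathbb C}\to\mathcal X$, real on $Q$.
- $v_j$ has weight $\le j$.
- $r^jv_j^\infty$ is the tangential part of a polynomial form in radial gauge.

Suppose $v_i$ has type $i$ for all $i<j$. By Lemma 1.3.1, $f_j$ takes values in $\mathcal X$ and has weight $\le j$. Since $v_0^\infty=0$, the limit $f_j^\infty$ comes from a Taylor coefficient of $Y$, evaluated on the polynomial connection $\sum_{i<j}r^iv_i^\infty$ on $E'$. Lemma 1.3.2(a) now gives $\Pi_jf_j^\infty=0$. Therefore
$$G_jf_j\ \text{ solves (2.2.2) and has type } j.\tag{2.2.3}$$

**Proposition 2.2.2.** *There are solutions $v_j$ of (2.2.2), defined for all $t\in\mathbb R$, such that $v_1=0$ and $v_j$ has type $j$. In the inner frame, $e^{jt}v_j$ is the tangential part of a form in radial gauge that is real analytic in $z=y/\lambda\in\mathbb R^4$.*

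*Proof.* The function $u_0$ does not depend on $x$, and the curvature of $I_\lambda$ is vertical to leading order. By (1.1.1), neither $g^{\beta\gamma}$, $g^{a\beta}$ nor the volume density has a linear term. Hence $f_1=0$, and we take $v_1=0$. This step uses the minimality of $\Sigma$.

The vertical part of $f_2$ comes only from the quadratic terms of $g^{\beta\gamma}$ and of the volume density. It is therefore even.

Let $j\ge2$, and suppose the earlier coefficients have been found. Then $e^{jt}f_j$ comes from an analytic form in $z$. Lemma 2.1.1 gives a solution $u'$ of
$$(\partial_t^2-\mathcal L)u'=e^{jt}f_j$$
that is analytic at $z=0$. Continue it to all $t$.

By (2.2.3), $u'-e^{jt}G_jf_j$ is an element of $\mathcal S^j$. Its vertical part is even when $j=2$. Write it as $u_-+u_+$ using Lemma 2.1.2. We can choose this splitting linearly and equivariantly, since all the spaces are finite-dimensional representations of $\Gamma$. Set
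$$e^{jt}v_j=u'-u_-=e^{jt}G_jf_j+u_+.$$
The first expression is analytic at $z=0$, by Lemma 2.1.1. In the second, $e^{-jt}u_+$ belongs to $\mathcal X$ and has its limit in $\ker(\Lambda-j)$. By Lemma 1.3.2(b), $v_j$ has type $j$. $\square$

## 3. Convergence away from the core

We do not know whether the series of Proposition 2.2.2 converges. In this chapter we keep finitely many of its terms and continue them to a convergent series on $t\ge t_0$.

### 3.1. A Cauchy–Kovalevskaya theorem

Fix an integer $K\ge2$. Keep $v_0,\dots,v_K$ from Proposition 2.2.2, and redefine
$$v_j=G_jf_j\qquad(j>K,\ t\ge t_0).$$
By (2.2.3), these functions have type $j$ and solve (2.2.2). Put
$$[v]_j=\sup_{x\in Q_{\mathbb C}}\delta(x)^j\big(\|v(x)\|+(j+1)^{-1}\|\partial_tv(x)\|\big).$$

**Proposition 3.1.1.** *There is a constant $C_1$ such that $[v_j]_j\le C_1^{j+1}$ for all $j$.*

*Proof.* The operator $M_p$ costs two derivatives, while $G_j$ in general gains only a factor $1/j$. The remedy is that each use of $M_p$ improves the weight bound by one. We therefore sort the terms by the number of times $M_p$ has been used.

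For $j\le K$, put $v_{j,0}=v_j$ and $v_{j,s}=0$ for $s>0$. For $j>K$, let $v_{j,s}$ be $G_j$ applied to the sum of the following terms of $f_j$:

- the monomials of $N_p$ evaluated on $v_{j_1,s_1},v_{j_2,s_2},\dots$, where $\sum s_i=s$;
- the terms $M_pv_{j-p,s-1}$.

Then $v_j=\sum_{s\le j}v_{j,s}$. By Lemma 1.3.1 and induction, $v_{j,s}$ has weight $\le j-s$.

Each derivative in a term of degree $j$ costs at most $Cj$. For $\nabla$ this follows from the weight bound, for $\partial_t$ from the definition of the norm, and for $X_a$ from (1.1.2). By Lemma 1.3.1(4), the extra powers of $\delta$ needed in (1.1.2) are available.

By (2.2.1), a monomial of $N_p$ therefore contributes to $[v_{j,s}]_j$ at most
$$C^{p+1}\prod_i[v_{j_i,s_i}]_{j_i}.$$
A term $M_p$ contributes at most
$$C^{p+1}\frac{j}{1+s}[v_{j-p,s-1}]_{j-p}.$$

Set $c_j=\sum_s s!\,j^{-s}[v_{j,s}]_j$, with $0^0=1$. If $s=\sum s_i$ and $j\ge\sum j_i$, the multinomial theorem gives
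$$\frac{s!}{j^s}\le\prod_i\frac{s_i!}{j_i^{s_i}}.$$
For the terms $M_p$ we have
$$\frac{s!}{j^s}\cdot\frac{j}{1+s}\le\frac{(s-1)!}{(j-p)^{s-1}}.$$

Let $c(\zeta)=\sum_{j\ge1}c_j\zeta^j$. The terms of $N_0$ with only one factor of positive degree were included in $\mathcal L$. Hence, coefficient by coefficient,
$$c(\zeta)\le\sum_{j=1}^Kc_j\zeta^j+C\Big(\frac{\zeta(1+c)^3}{1-C\zeta}+c^2+c^3\Big).\tag{3.1.1}$$
By the implicit function theorem, the corresponding equation has an analytic solution vanishing at $\zeta=0$. By induction this solution majorizes $c$. So $c_j$ grows at most geometrically.

Since $j^s/s!\le e^j$, we have $[v_j]_j\le e^jc_j$. $\square$

Thus $u=\sum r^jv_j$ solves (1.3.2) exactly over a neighborhood of $\Sigma_0$, in the region
$$\lambda e^{t_0}\le r\le\rho_0.$$
The radius $\rho_0>0$ is independent of $\lambda$.

Derivatives in $x$ and $\theta$ cost only powers of $j$. Higher derivatives in $t$ are controlled by the equation. So all derivatives of $u-u_0$ in $(x,t,\theta)$ are $O(r^2)$.

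The series $B=\sum r^jv_j^\infty$ is a convergent series of homogeneous polynomials. After decreasing $\rho_0$, it defines a smooth connection on $E'$ over $r\le\rho_0$. It satisfies $Y(B)^\tau=0$. Since $\mu$ vanishes on $\Sigma$, (1.3.3) shows that $B$ is Yang–Mills.

We need a linear version of this construction. Put $j_0=w_0+3$. Let $\beta:Q_{\mathbb C}\to\mathcal S^{w_0}$ be bounded, holomorphic, equivariant and real on $Q$.

**Proposition 3.1.2.** *After decreasing $\rho_0$ independently of $\beta$, the linearization of (1.3.2) at $u$ has a solution*
$$w=\lambda^{j_0}\beta+\sum_{j>j_0}r^jw_j,\qquad \lambda e^{t_0}\le r\le\rho_0.$$
*The last sum, together with all its derivatives in $(x,t,\theta)$, is $O(r^{j_0+1})$.*

*Proof.* By (1.3.1), $w_{j_0}=e^{-j_0t}\beta$ belongs to $\mathcal X$ and has limit zero. Define the later $w_j$ by applying $G_j$ to the linearized forcing terms. All their limits vanish, so the projections $\Pi_j$ cause no error.

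The estimates in the preceding proof give a majorant inequality
$$b(\zeta)\le b_{j_0}\zeta^{j_0}+\Phi(\zeta)b(\zeta).$$
Here $\Phi$ is analytic, independent of $\beta$, and $\Phi(0)=0$. The majorant converges wherever $\Phi<1$. $\square$

### 3.2. Approximate solutions and Jacobi fields

Let $\chi(t)$ be a smooth function equal to $0$ for $t\le t_0$ and to $1$ for $t\ge t_0+1$. Define a connection $A=A^\lambda$ on $E$, in radial gauge, by
$$A^\tau=\sum_{j\le K}r^jv_j+\chi\sum_{j>K}r^jv_j.$$

**Proposition 3.2.1.** *The connection $A$ is smooth on $r\le\rho_0$ and converges smoothly to $B$ off $\Sigma$ as $\lambda\to0$. Moreover,*
$$A-I_\lambda=O(\varrho),\qquad Y(A)=O(\lambda^{K-2}).$$
*Both estimates persist after applying any number of derivatives $X_a$ and $\varrho\,\partial_\beta$.*

*Proof.* Smoothness and the first estimate follow from Propositions 2.2.2 and 3.1.1, since $v_1=0$. Convergence follows from the definition of $\mathcal X$.

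On $t\le t_0+1$, the form $\lambda^3Y(A)$ is a smooth function of $(\lambda,x,z)$. The Taylor coefficients in $\lambda$ of its tangential part vanish through order $K$. By (1.2.1) and smoothness at $z=0$, so do those of its radial part. This proves the second estimate in that region.

For $t\ge t_0+1$, the tangential part vanishes exactly. By (1.3.3), the radial part is $O(\lambda^{K+1}r^{-3})$. $\square$

In particular, in the frame parallel along normal geodesics,
$$F_A=F_{I_\lambda}^{\rm vert}+O(1),\tag{3.2.1}$$
where $F_{I_\lambda}^{\rm vert}$ is the curvature of the instanton in the normal fiber.

For $\beta$ as above, define a form on each normal fiber by
$$f^0_\beta=J_I(\chi\beta).$$
It is smooth and vanishes near $0$. It satisfies $d_I^*f_\beta^0=0$. Its tangential part has compact support, and its radial part is a multiple of $|z|^{-3}$ on each ray near infinity. In particular $f_\beta^0\in L^2(\mathbb R^4)$.

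**Proposition 3.2.2.** (a) *Let $w$ be the solution associated with $\beta$ in Proposition 3.1.2. As $\lambda\to0$,*
$$\lambda^{1-j_0}J_A(\chi w)-\lambda^{-2}f_\beta^0(x,y/\lambda)\longrightarrow0\quad\text{in }L^2.$$

(b) *Let $\psi$ be an $L^2$-section over $\Sigma_0$ of the bundle with fiber $\mathcal Z$. If $\int_{\Sigma_0}\langle\psi,f^0_\beta\rangle=0$ for every $\beta$, then $\psi=0$.*

*Proof.* (a) On $t_0\le t\le t_0+1$, the difference is $O(\lambda^{-1})$ by Proposition 3.1.2. This region has volume $O(\lambda^4)$.

For larger $t$ both terms are radial. By the linearized form of (1.3.3), their difference is $\lambda r^{-3}O(\lambda+r^2)$. Its $L^2$-norm tends to zero.

(b) For $Z\in\mathcal Z$, put $\xi=-\int_r^\infty Z(\partial_r)\,dr$ and $Z^\flat=Z-d_I\xi$. Then $Z^\flat$ is in radial gauge and belongs to $\mathcal S^{w_0}$.

The map $Z\mapsto Z^\flat$ is injective. Indeed, $\xi$ is bounded near $0$ and is $O(r^{-2})$ at infinity. If $Z=d_I\xi$, integration by parts and $d_I^*Z=0$ give $\|Z\|_{L^2}=0$.

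Likewise $\langle d_I\xi,f_\beta^0\rangle=0$. Therefore
$$\langle Z,f_\beta^0\rangle=\int\langle Z^\flat,(\mathcal L-\partial_t^2)(\chi\beta)\rangle\,dt=\pm\omega(Z^\flat,\beta).$$
Averages over $\Gamma$ of polynomial maps are admissible choices of $\beta$. They are dense among continuous equivariant maps over $\Sigma_0$. Since $\omega$ is nondegenerate, $\psi^\flat=0$, and so $\psi=0$. $\square$

## 4. Exact solutions

In this chapter we correct $A$ to a Yang–Mills connection.

### 4.1. A uniform estimate

Choose a smooth convex ${\rm O}(4)$-invariant body
$$\mathcal B\subset[0,\infty)\times\{|y|\le1\}$$
containing $[0,\infty)\times\{|y|\le\frac12\}$ and $[1,\infty)\times\{|y|\le1\}$. Let $d(x)$ be the distance in $\Sigma_0$ to its boundary. For small $\rho<\rho_0$, put
$$U=\{(x,y):x\in\Sigma_0,\ (d(x)/\rho,\,y/\rho)\in\mathcal B\}.$$
If $\Sigma_0$ is closed, $U$ is the tube $r\le\rho$. The mean curvature $H$ of $\partial U$ is at least $-C$ everywhere, and at least $1/\rho$ where $d\ge\rho$. Here $C$ is independent of $\rho$.

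Let $L=J_A+d_Ad_A^*$. Let $\mathcal D$ consist of the $H^2$ forms $v$ such that $v$ is normal along $\partial U$ and $d_A^*v=0$ on $\partial U$. This is an elliptic self-adjoint boundary problem. The Weitzenböck formula gives its quadratic form:
$$\mathcal Q_A(v)=\int_U|\nabla_Av|^2+\langle{\rm Ric}\,v,v\rangle+2\langle F_A\cdot v,v\rangle+\int_{\partial U}H|v|^2.\tag{4.1.1}$$

Apply the Poincaré and trace inequalities to $|v|$ on pieces of diameter comparable to $\rho$. They give
$$\rho^{-2}\int_U|v|^2+\rho^{-1}\int_{\partial U}|v|^2\le C\Big(\int_U|\nabla_Bv|^2+\rho^{-1}\int_{\partial U\cap\{d\ge\rho\}}|v|^2\Big).$$
The connection $B$ does not depend on $\rho$. We may therefore fix $\rho$ so small that
$$\mathcal Q_B\ \text{is positive definite}.\tag{4.1.2}$$

For each $\beta$, define
$$W_\beta=\lambda^{1-j_0}\chi w-d_A\xi,$$
where $\xi$ vanishes on $\partial U$ and is chosen so that $d_A^*W_\beta=0$. By Kato's inequality, the Dirichlet Laplacian $d_A^*d_A$ has a uniformly bounded inverse on $L^2$.

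For fixed $l$, the $H^l$-norms of $\xi$ and $W_\beta$ are therefore bounded by powers of $\lambda^{-1}$. Here and below, constants may depend on $K$ and $\beta$, but the exponents do not.

Put $f_\beta=LW_\beta$. By (1.2.1),
$$f_\beta=\lambda^{1-j_0}J_A(\chi w)-[Y(A),\xi].$$
If $K$ is large, Propositions 3.2.1 and 3.2.2(a) give
$$f_\beta-\lambda^{-2}f_\beta^0(x,y/\lambda)\longrightarrow0\quad\text{in }L^2(U).\tag{4.1.3}$$

**Proposition 4.1.1.** *There are $\beta_1,\dots,\beta_N$ and $c>0$ such that, for all small $\lambda$ and all $v\in\mathcal D$,*
$$\|Lv\|_{L^2}+\sum_{\nu=1}^N|\langle v,f_{\beta_\nu}\rangle|\ge c\|v\|_{L^2}.$$

*Proof.* Take a dense sequence $\beta_\nu$. If the assertion fails, there are $\lambda_i\to0$ and $v_i\in\mathcal D$ with
$$\|v_i\|_{L^2}=1,\qquad\|Lv_i\|_{L^2}\to0,\qquad\langle v_i,f_{\beta_\nu}\rangle\to0\ \text{ for every }\nu.$$
We first derive bounds for $v=v_i$, omitting the index.

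Choose smooth functions of $r$ with $\zeta_1^2+\zeta_2^2=1$. We take $\zeta_1=1$ near $0$ and $\zeta_1=0$ for $r\ge\rho_1$, where $\rho_1<\rho/2$ will be fixed shortly. Then
$$\mathcal Q_A(v)\ge\mathcal Q_A(\zeta_1v)+\mathcal Q_A(\zeta_2v)-C.$$
The curvature is bounded on the support of $\zeta_2$, so
$$\mathcal Q_A(\zeta_2v)\ge\tfrac12\|\nabla_A(\zeta_2v)\|^2-C.$$

Write $v'=\zeta_1v$ in the frame parallel along normal geodesics. Relative to the connection pulled back from $\Sigma$, the Levi-Civita coefficients are $O(r)$ in vertical directions and $O(1)$ in horizontal directions. Let $\nabla^\lambda$ and $q_\lambda$ be the fiberwise rescalings of $\nabla_I$ and $q$.

Inserting (1.1.1), Proposition 3.2.1 and (3.2.1) into (4.1.1), we obtain
$$\mathcal Q_A(v')\ge\int_{\Sigma_0}q_\lambda(v')+\tfrac14\|Xv'\|^2-C_0\int\varrho^2|\nabla^\lambda v'|^2-C.\tag{4.1.4}$$
The constant $C_0$ is independent of $\rho_1$. On the support of $v'$, the boundary of $U$ is a union of normal discs. Its contribution has been absorbed by the trace inequality in the horizontal directions.

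In each fiber write
$$v'=\psi^\lambda+v'',\qquad\psi^\lambda=\lambda^{-2}\psi(x,y/\lambda),\qquad\psi(x,\cdot)\in\mathcal Z,$$
with $v''$ orthogonal to the rescaled space $\mathcal Z$ on $r\le\lambda$. This projection is equivariant and uniformly bounded in $L^2$. Hence
$$\|\psi\|\le C,\qquad\|X\psi\|\le C\|Xv'\|.$$
The decay of the elements of $\mathcal Z$ gives $\int\varrho^2|\nabla^\lambda\psi^\lambda|^2\le C$. By (2.1.2),
$$q_\lambda(v')=q_\lambda(v'')\ge c\int|\nabla^\lambda v''|^2+\varrho^{-2}|v''|^2.$$
Choose $\rho_1$ so small that the contribution of $v''$ to the $C_0$-term in (4.1.4) is absorbed. Since $\mathcal Q_A(v)\to0$, we conclude that
$$\|\psi\|_{H^1(\Sigma_0)}^2+\|Xv'\|^2+\|\nabla_A(\zeta_2v)\|^2+\int|\nabla^\lambda v''|^2+\varrho^{-2}|v''|^2\le C.\tag{4.1.5}$$

Pass to a subsequence. Then $\psi_i\to\psi_\infty$ in $L^2(\Sigma_0)$. On compact subsets of $U\setminus\Sigma$, the forms $v_i$ converge weakly in $H^1$ and strongly in $L^2$ to a form $v_\infty$. By (4.1.5),
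$$\int_U|\nabla_Bv_\infty|^2+r^{-2}|v_\infty|^2<\infty.$$

The limit is normal along $\partial U$. It annihilates, under $\mathcal Q_B$, all test forms that are normal along $\partial U$ and vanish near $\Sigma$. The last bound allows us to test with cut-offs of $v_\infty$ and pass to the limit. Thus $\mathcal Q_B(v_\infty)=0$, and $v_\infty=0$ by (4.1.2).

The weight $\varrho^{-2}$ in (4.1.5) prevents $v_i-\psi_i^{\lambda_i}$ from concentrating near $\Sigma$. Hence $v_i-\psi_i^{\lambda_i}\to0$ in $L^2(U)$, and $\|\psi_\infty\|=1$.

On the other hand, (4.1.3) gives $\int_{\Sigma_0}\langle\psi_\infty,f^0_{\beta_\nu}\rangle=0$ for all $\nu$. This contradicts Proposition 3.2.2(b). $\square$

Fix an integer $k>n/2+2$. We use Sobolev norms defined by a fixed smooth connection on $E$.

**Corollary 4.1.2.** *There is a linear map $R:H^{k-2}(U)\to H^k(U)$ such that*
$$LR={\rm Id},\qquad d_A^*Rh=0\ \text{ on }\partial U,\qquad\|R\|\le C\lambda^{-\kappa}.$$
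*The exponent $\kappa$ is independent of $K$.*

*Proof.* Proposition 4.1.1 says that the adjoint of
$$(v,s)\longmapsto Lv+\sum s_\nu f_{\beta_\nu},\qquad v\in\mathcal D,$$
is bounded below. This operator therefore has a right inverse $h\mapsto(v,s)$ with $\|v\|_{L^2}+|s|\le C\|h\|_{L^2}$. Set
$$Rh=v+\sum s_\nu W_{\beta_\nu}.$$

By Proposition 3.2.1, the lower-order coefficients of the boundary problem, and their derivatives up to order $k$, are bounded by a fixed power of $\lambda^{-1}$. Elliptic estimates and interpolation give the stated bound. $\square$

### 4.2. The realization theorem

**Theorem 4.2.1.** *Let $(M,g)$ be a real-analytic Riemannian manifold of dimension $n\ge5$. Let $\Sigma$ be an embedded minimal submanifold of codimension four with orientable normal bundle. Let $\Sigma_0\subset\Sigma$ be a compact domain with smooth, possibly empty, boundary.*

*Then there are a tubular neighborhood $U$ of $\Sigma_0$, an ${\rm SO}(3)$-bundle $E$ over $U$, and smooth Yang–Mills connections $A_\lambda$ on $E$, for all small $\lambda>0$, with the following properties.*

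1. *Off $\Sigma_0$, the $A_\lambda$ converge smoothly, modulo gauge, to a Yang–Mills connection $B$ that is smooth on all of $U$, on a bundle $E'$.*
2. *As measures on $U$,*
$$|F_{A_\lambda}|^2dV\rightharpoonup|F_B|^2dV+8\pi^2H^{n-4}\lfloor\Sigma_0.$$
3. *At every point of $\Sigma_0$, the bubble is the basic instanton of scale $\lambda$ in the normal space.*

*Proof.* Increase $\kappa$ if necessary so that $\|A\|_{C^k}\le C\lambda^{-\kappa}$. Choose $K>k+4\kappa+2$, and also large enough for (4.1.3). Then construct $A$, $B$ and $U$ as above.

We solve
$$Y(A+v)+d_{A+v}d_A^*v=0.\tag{4.2.1}$$
The left side is $Y(A)+Lv+\mathcal N(v)$, where $\mathcal N$ has quadratic and cubic terms. On the unit ball of $H^k$,
$$\|\mathcal N(v)-\mathcal N(v')\|_{H^{k-2}}\le C\lambda^{-\kappa}\big(\|v\|_{H^k}+\|v'\|_{H^k}\big)\|v-v'\|_{H^k}.$$
Also $\|Y(A)\|_{H^{k-2}}\le C\lambda^{K-k}$. Hence
$$h\longmapsto-Y(A)-\mathcal N(Rh)$$
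is a contraction on a ball of radius $C'\lambda^{K-k}$ in $H^{k-2}$, for small $\lambda$. Its fixed point gives a solution $v=Rh$ of (4.2.1), with $\|v\|_{H^k}\to0$. By elliptic regularity, $v$ is smooth.

Put $A_\lambda=A+v$ and $\gamma=d_A^*v$. Applying $d_{A_\lambda}^*$ to (4.2.1) gives $d_{A_\lambda}^*d_{A_\lambda}\gamma=0$. Since $\gamma=0$ on $\partial U$, integration by parts yields $d_{A_\lambda}\gamma=0$. Thus $Y(A_\lambda)=0$.

Properties (1) and (3) follow from Proposition 3.2.1 and elliptic regularity.

By (3.2.1), $F_{A_\lambda}-F_{I_\lambda}^{\rm vert}$ is uniformly bounded. It converges to $F_B$ off $\Sigma_0$. Moreover $F_{I_\lambda}^{\rm vert}\to0$ in $L^1$, while its squared norm converges to $8\pi^2H^{n-4}\lfloor\Sigma_0$. This proves (2). $\square$

**Corollary 4.2.2.** *Let $\Sigma$ be a closed submanifold of codimension four, with orientable normal bundle, in a real-analytic Riemannian manifold. Let $l$ be a positive integer. Then $\Sigma$ is minimal if and only if, on some neighborhood, $(\Sigma,8\pi^2l)$ is the blow-up locus of smooth Yang–Mills connections with smooth limit.*

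*Proof.* If $\Sigma$ is minimal, take the direct sum of $l$ copies of $A_\lambda$. Conversely, a smooth limit is stationary, so the blow-up locus is stationary by [Ti, Corollary 4.5.2]. Its multiplicity is constant, so $\Sigma$ is minimal. $\square$

*Remark 1.* Suppose the normal bundle is not orientable. Apply Theorem 4.2.1 on the corresponding double cover of a tube, and push the connections forward. This realizes $\Sigma_0$ with multiplicity $16\pi^2$, on a bundle of real rank six.

*Remark 2.* Direct sums also realize, near any point, every finite sum of minimal submanifolds with positive integer multiplicities. The submanifolds may intersect in any way.

## 5. Holomorphic cycles

In this chapter we prove a converse to [Ti, Theorem 4.3.3] on closed manifolds.

### 5.1. A global converse on projective manifolds

Let $X$ be a connected projective manifold of complex dimension at least two. Fix a Kähler form in the class of an ample line bundle, which defines slope stability. Replacing the line bundle by a power, we denote it by $\mathcal O(1)$ and assume it is very ample.

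We use two published results.

(R) Let $\mathcal I$ be a torsion-free sheaf of rank one. For all large $d$, the kernel of the evaluation map
$$H^0(\mathcal I(d))\otimes\mathcal O\to\mathcal I(d)$$
is slope stable [Re].

(G) Let $\mathcal F_s$ be a flat family of slope-stable torsion-free sheaves with fixed determinant, locally free for $s\ne0$. As $s\to0$, the Hermitian-Yang-Mills connections of $\mathcal F_s$ converge, in Tian's compactification, to the admissible connection of $\mathcal F_0^{**}$. The blow-up cycle is the codimension-two support cycle of $\mathcal F_0^{**}/\mathcal F_0$, counted with lengths. This is a special case of the continuity of the comparison map in [GSTW].

**Theorem 5.1.1.** *Let $Z=\sum m_iZ_i$ be a nonzero effective cycle of complex codimension two in $X$. Then there are smooth Hermitian-Yang-Mills connections on a fixed unitary bundle over $X$ whose blow-up locus is $Z$, with multiplicity $8\pi^2m_i$ along $Z_i$.*

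*Proof.* In the local ring at the generic point of each $Z_i$, choose an ideal of colength $m_i$. Let $\mathcal I\subset\mathcal O$ be the intersection of the corresponding primary ideal sheaves.

Take $d$ so large that (R) applies, $\mathcal I(d)$ is globally generated, and
$$N=h^0(\mathcal I(d))>\dim X.$$
A basis of sections defines a map $\sigma:\mathcal O(-d)\to\mathcal O^N$. Let $\mathcal F_0$ be its cokernel.

Since $\sigma$ vanishes only in codimension at least two, $\mathcal F_0$ is torsion-free. Its dual is the kernel in (R). Therefore $\mathcal F_0$ is slope stable.

Because $N>\dim X$, there is a nowhere vanishing map $\sigma':\mathcal O(-d)\to\mathcal O^N$. Near $s=0$, the cokernels $\mathcal F_s$ of $\sigma+s\sigma'$ form a flat family with determinant $\mathcal O(d)$. They are locally free for all but finitely many $s$. They are stable for small $s$, since stability is open. So (G) applies.

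It remains to compute the cycle. Let $\mathcal R$ be the local ring at a point of codimension two. There $\mathcal F_0^{**}$ is free, and $\mathcal T=\mathcal F_0^{**}/\mathcal F_0$ has finite length. The definition of $\mathcal F_0$ gives
$${\rm Ext}^2_{\mathcal R}(\mathcal T,\mathcal R)\cong{\rm Ext}^1_{\mathcal R}(\mathcal F_0,\mathcal R)\cong\mathcal R/\mathcal I.$$
By local duality, $\mathcal T$ and $\mathcal R/\mathcal I$ have the same length. Hence the support cycle is exactly $Z$. $\square$

### 5.2. Final remarks

Theorem 4.2.1 shows that the balancing conditions in gluing constructions restrict the pair formed by the blow-up locus and the limit connection. They place no restriction on the submanifold alone. To obtain solutions on a closed manifold, one needs a global Yang–Mills connection that is suitably balanced along $\Sigma$. We make no claim about its existence. Theorem 5.1.1 is global, but its limit connection may be singular and its rank depends on the cycle.

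Analyticity of the metric is essential to Proposition 3.1.1, and we do not know whether Theorem 4.2.1 holds for all smooth metrics. It covers, for example, Euclidean spaces, symmetric spaces and all Einstein manifolds.

If $\Sigma$ is associative or Cayley, Theorem 4.2.1 produces Yang–Mills connections, but we have not shown that they can be chosen to be instantons. That would require an analogue of Lemma 1.3.1(3) for the first-order equation.

## References

[AHS] M. F. Atiyah, N. J. Hitchin and I. M. Singer, Self-duality in four-dimensional Riemannian geometry, *Proc. Roy. Soc. London A* **362** (1978), 425–461.

[Br] S. Brendle, On the construction of solutions to the Yang-Mills equations in higher dimensions, arXiv:math/0302093.

[CL] E. A. Coddington and N. Levinson, *Theory of Ordinary Differential Equations*, McGraw-Hill, 1955.

[DP] G. De Philippis and A. Pigati, Non-degenerate minimal submanifolds as energy concentration sets: a variational approach, *Comm. Pure Appl. Math.* **77** (2024).

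[DS] S. Donaldson and E. Segal, Gauge theory in higher dimensions, II, *Surveys in Differential Geometry* **16** (2011), 1–41.

[ES] P. Ebenfelt and H. S. Shapiro, The mixed Cauchy problem for holomorphic partial differential operators, *J. Anal. Math.* **65** (1995).

[Fo] G. B. Folland, Harmonic analysis of the de Rham complex on the sphere, *J. Reine Angew. Math.* **398** (1989), 130–143.

[Ga] M. Gauvrit, Pohozaev identities and bubbling obstruction for Yang-Mills fields in conformal dimension, arXiv:2604.21514.

[Gr] H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, *Ann. of Math.* **68** (1958), 460–472.

[GSTW] D. Greb, B. Sibley, M. Toma and R. Wentworth, Complex algebraic compactifications of the moduli space of Hermitian Yang–Mills connections on a projective manifold, *Geom. Topol.* **25** (2021).

[Ha] A. Haydys, Gauge theory, calibrated geometry and harmonic spinors, *J. London Math. Soc.* **86** (2012), 482–498.

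[Hö] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.

[PR] F. Pacard and M. Ritoré, From constant mean curvature hypersurfaces to the gradient theory of phase transitions, *J. Differential Geom.* **64** (2003), 359–423.

[Re] N. Rekuski, Stability of kernel sheaves associated to rank one torsion-free sheaves, *Math. Z.* **307** (2024).

[Ti] G. Tian, Gauge theory and calibrated geometry, I, *Ann. of Math.* **151** (2000), 193–268.

[W1] T. Walpuski, $G_2$-instantons, associative submanifolds and Fueter sections, *Comm. Anal. Geom.* **25** (2017).

[W2] T. Walpuski, ${\rm Spin}(7)$-instantons, Cayley submanifolds and Fueter sections, *Comm. Math. Phys.* **352** (2017), 1–36.

[WY] A. Waldron and H. Yin, The Yang-Mills equation near instanton-anti-instanton configurations, arXiv:2604.15200.

[Yi] H. Yin, On the blow-up of Yang-Mills fields in dimension four, arXiv:2303.14015.
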